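\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\bk}{\mathbf{k}}

\begin{document}
\title[Kakeya-Type Sets and Convex Bases]{Kakeya-Type Sets and Maximal Operators associated to convex bases in $\R^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a necessary and sufficient condition on a homothecy invariant collection of convex sets in $\R^n$ for its maximal operator to be bounded on $L^p(\R^n)$. The condition is the same for all $1<p<\infty$. Consequently every homothecy invariant density basis of convex sets differentiates $L(\log L)^k$ for some $k$, and the boundedness of a directional maximal operator is independent of $p$ in every dimension. Examples show that the condition cannot be tested on planar projections and that invariance under dilations cannot be dropped.
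\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the $L^p(\R^n)$ boundedness of maximal operators that average over convex sets. We show that, when the collection of sets is invariant under translations and dilations, only two things can happen. Either the collection admits Kakeya-type sets and the operator is unbounded on $L^p$ for every $p<\infty$, or the operator is bounded on $L^p$ for every $p>1$. The model case is the operator $M_\Omega$ associated to the rectangles in the plane that point in a set of directions $\Omega$. Nagel, Stein and Wainger \cite{NSW} and Sj\"ogren and Sj\"olin \cite{SS} proved that $M_\Omega$ is bounded when $\Omega$ is lacunary of finite order. Bateman and Katz \cite{BK} used percolation to prove that it is unbounded when $\Omega$ is the Cantor set.

Bateman \cite{Ba} stated that $M_\Omega$ is unbounded whenever a certain splitting number, the lacunary value $\lambda(\Omega)$, is infinite. Hagelstein, Radillo-Murguia and Stokolos \cite{HRS} found a gap in the argument and proved the statement under an additional separation hypothesis. Kroc, Lee and Pramanik \cite{KLP} have since removed that hypothesis. The corresponding dichotomy for convex sets in the plane was stated by Hagelstein and Stokolos \cite{HS2}, with a proof that relied on \cite{Ba}, and it is the subject of the recent preprint \cite{plane}. We claim no novelty for the dichotomy when $n=2$.

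Less is known when $n\ge3$. Hagelstein and Stokolos \cite{HS1} showed that a homothecy invariant density basis of convex sets differentiates $L^p$ for sufficiently large $p$. For sets of directions, Parcet and Rogers \cite{PR} proved an almost orthogonality principle and characterized boundedness on $L^p$ by a recursive condition that involves $L^p$ operator norms. They left open whether the class of good sets of directions depends on $p$. They also suggested that a set of directions should be good if its projections onto all planes, its \emph{shadows}, are uniformly lacunary.

We associate to a collection $\cB$ of convex sets a number $\Lambda(\cB)$ that measures how many times $\cB$ can be split in two by pairs of thin parallel slabs. Our main result is that the maximal operator $M_\cB$ is bounded on every $L^p$, $p>1$, if $\Lambda(\cB)$ is finite, and on no $L^p$, $p<\infty$, if it is infinite. This contains the main theorem of \cite{HRS}, extends the planar dichotomy to every dimension, and answers the first question of Parcet and Rogers. We also show that their suggestion about shadows is false.

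In Section \ref{s2} we define $\Lambda(\cB)$, state the main theorem, and reduce it to three lemmas. Section \ref{s3} constructs Kakeya-type sets by a version of the percolation argument of \cite{BK} in which random phases take the place of the dyadic grid. Section \ref{s4} adapts the almost orthogonality argument of \cite{PR} to convex sets. Section \ref{s5} contains the main new step, a choice of coordinates in which almost orthogonality yields a bound. Section \ref{s6} gives the two examples, and Section \ref{s7} lists some questions that remain.

\section{Terminology and Statement of Main Theorem}\label{s2}

Throughout, $n\ge2$, and $C,c$ are positive constants that depend only on $n$ and may change from line to line. We write $p'=p/(p-1)$.

A \emph{convex basis} is a nonempty collection $\cB$ of nonempty bounded open convex subsets of $\R^n$ that is closed under translations and positive dilations. Its maximal operator is
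$$M_\cB f(z)=\sup_{z\in K\in\cB}\frac1{|K|}\int_K|f|.$$
The basis \emph{differentiates} $f$ if, for almost every $z$, the averages of $f$ over sets $K\in\cB$ containing $z$ tend to $f(z)$ as $\operatorname{diam}K\to0$. It is a \emph{density basis} if it differentiates $\chi_E$ for every measurable set $E$.

The \emph{width} of a convex set $K$ is the norm
$$w_K(\xi)=\sup_{z,z'\in K}\xi\cdot(z-z'),\qquad \xi\in\R^n.$$
Let $\omega\in\R^n\setminus\{0\}$. An \emph{$(N,\epsilon)$-tree with axis $\omega$} consists of convex sets $K_\theta$, indexed by the binary strings $\theta$ of length $N$, and vectors $\xi_v\in\R^n$, indexed by the binary strings $v$ of length less than $N$, such that
\begin{equation}\label{tree}
w_{K_\theta}(\xi_v-i\omega)\le\epsilon\,w_{K_\theta}(\omega)\quad\text{whenever $i\in\{0,1\}$ and $vi$ is a prefix of $\theta$.}
\end{equation}
A tree of depth $N=0$ is a single set. A tree contains trees of all smaller depths with the same axis. Condition \eqref{tree} is unaffected if the sets $K_\theta$ are separately translated and dilated, or if $\omega$ and all the $\xi_v$ are multiplied by one positive number. We define
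$$\Lambda(\cB)=\sup\{N\ge2:\ \cB\text{ contains an }(N,1/N)\text{-tree}\}.$$
Taking $\xi_v=\omega/2$ shows that $\Lambda(\cB)\ge2$.

For $\Omega\subset\mathbb S^{n-1}$, let $\cB_\Omega$ consist of the open circular cylinders, or \emph{tubes}, whose axis has direction in $\Omega$ and whose length is at least the diameter of their cross section. Put $M_\Omega=M_{\cB_\Omega}$. The operator $D_\Omega$ of maximal averages over centered segments with directions in $\Omega$ is bounded on the same spaces $L^p$, $p>1$. Indeed, $D_\Omega f\le M_\Omega f\le CD_\Omega(M_{HL}f)$ for continuous $f$, where $M_{HL}$ is the Hardy--Littlewood operator.

An \emph{$(N,\epsilon)$-tree of directions} is defined by \eqref{tree} with $w_{K_\theta}(\xi)$ replaced by $|\xi\cdot u_\theta|$, where $u_\theta\in\Omega$ and $\omega\cdot u_\theta\ne0$. In the hyperplane $\{\omega\cdot u=1\}$, this says that the directions below $v0$ and those below $v1$ lie in two parallel slabs that are thin compared with the distance between them. The orientation of the slabs may depend on $v$.

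When $n=2$ we follow \cite{HRS} and consider sets of slopes $\Omega\subset[0,1]$. A closed dyadic interval has rank at least $0$ if it meets $\Omega$. It has rank at least $r+1$ if it contains a dyadic interval both of whose halves have rank at least $r$. The lacunary value $\lambda(\Omega)$ is the rank of $[0,1]$.

\begin{thm}\label{t1}
Let $\cB$ be a convex basis in $\R^n$.
\begin{enumerate}[\rm(i)]
\item If $2\le N\le\Lambda(\cB)$ is an integer and $0<\alpha<1$, there is a bounded set $E$ of positive measure with
$$|\{M_\cB\chi_E>\alpha\}|\ge\frac{\log N}{32\log(8n/(1-\alpha))}\,|E|.$$
\item If $\Lambda(\cB)<\infty$, there is a number $k\le\Lambda(\cB)^C$ such that
$$\|M_\cB f\|_p\le(p')^k\|f\|_p\qquad\text{for all }1<p\le2.$$
\end{enumerate}
Thus $M_\cB$ is unbounded on $L^p(\R^n)$ for every $1\le p<\infty$ if $\Lambda(\cB)=\infty$, and is bounded on $L^p(\R^n)$ for every $1<p\le\infty$ otherwise.
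\end{thm}

\begin{cor}\label{c1}
A convex basis $\cB$ in $\R^n$ is a density basis if and only if $\Lambda(\cB)<\infty$. In that case it differentiates every function that is locally in $L(\log L)^k$, with $k$ as above. In particular it differentiates $L^p(\R^n)$ for every $p>1$.
\end{cor}

\begin{cor}\label{c2}
Let $\Omega\subset\mathbb S^{n-1}$ be nonempty. If $\Omega$ contains an $(N,1/N)$-tree of directions for every $N$, then $M_\Omega$ is unbounded on $L^p(\R^n)$ for every $1\le p<\infty$. Otherwise it is bounded for every $p>1$. If $n=2$ and $\Omega\subset[0,1]$ has $\lambda(\Omega)\ge4$, then $\|M_\Omega\|_{L^p\to L^p}\ge c\,(\log\lambda(\Omega))^{1/p}$.
\end{cor}

The hypothesis of \cite[Theorem 1]{HRS} implies $\lambda(\Omega)=\infty$, so that theorem follows from the last assertion.

The proof of Theorem \ref{t1} rests on three lemmas. The first gives part (i).

\begin{lem}\label{l1}
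If a convex basis contains an $(N,1/N)$-tree with $N\ge2$, then the conclusion of Theorem \ref{t1}(i) holds for every $0<\alpha<1$.
\end{lem}

For the other two, fix $1<p\le2$. If $\cS$ is a finite collection of bounded open convex sets, let $M_\cS$ be the maximal operator of the basis they generate, and put
$$\mu(\cS)=\|M_\cS\|_{L^p\to L^p},\qquad \mu(\emptyset)=0.$$
The function $\mu$ is finite, monotone and subadditive, and it is positive on nonempty collections.

Given linearly independent vectors $e_1,\dots,e_k$, let $a_i(K)$ be the power of $2$ with $a_i(K)/2<w_K(e_i)\le a_i(K)$. For $\xi=\sum t_ie_i$ put $\|\xi\|_K=\max_i a_i(K)|t_i|$. Then
\begin{equation}\label{triv}
w_K(\xi)\le n\|\xi\|_K .
\end{equation}
The reverse inequality fails on the \emph{cancellation sets}
$$\cS[\xi,\eta]=\{K\in\cS:\ w_K(\xi)<\eta\|\xi\|_K\}.$$
These depend on $\xi$ only through the line it spans. For $\nu\in\Z^k$ we also write $\zeta_K(\nu)=\sum_i\nu_ie_i/a_i(K)$.

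\begin{lem}\label{l2}
For every finite $\cS$, every basis $e_1,\dots,e_n$ of $\R^n$ and every $0<\eta\le1/2$,
$$\mu(\cS)\le(p'/\eta)^C\Big(1+\sup_{\xi\in\R^n}\mu(\cS[\xi,\eta])\Big).$$
\end{lem}

\begin{lem}\label{l3}
For each integer $N\ge3$ there are numbers $N^{-C}\le\eta\le1/2$ and $0\le b\le N^C$ with the following property. Suppose that $\cS$ is finite and nonempty and contains no $(N,1/N)$-tree, and let $0<\tau\le1/2$. Then there are $\cS'\subset\cS$ and a basis $e_1,\dots,e_n$ of $\R^n$ such that
$$\mu(\cS')\ge\tau^b\mu(\cS)\qquad\text{and}\qquad\mu(\cS'[\xi,\eta])\le\tau\mu(\cS')\quad\text{for all }\xi\in\R^n.$$
\end{lem}

\begin{proof}[Proof of Theorem \ref{t1}(ii)]
Let $N=\Lambda(\cB)+1$ and let $\cS\subset\cB$ be finite and nonempty. Take $\eta$ and $b$ from Lemma \ref{l3}, let $D=(p'/\eta)^C$ be the constant of Lemma \ref{l2}, and let $\tau=1/(2D)$. The two lemmas give $\mu(\cS')\le D+\mu(\cS')/2$. Hence $\mu(\cS)\le(2D)^{b+1}$. Since $p'\ge2$ and $\Lambda(\cB)\ge2$, this is at most $(p')^{\Lambda(\cB)^C}$.

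The members of $\cB$ are open, so for each $f$ a countable subcollection determines $M_\cB f$. Monotone convergence now gives (ii). Boundedness for $p>2$ follows by interpolation with $L^\infty$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c1}]
By the theorem of Busemann and Feller (\cite{BF}; see \cite[Chapter III]{dG}), a homothecy invariant density basis satisfies $|\{M_\cB\chi_E>1/2\}|\le A|E|$ for some $A$ and all bounded measurable $E$. Part (i) then forces $\Lambda(\cB)<\infty$. Conversely, part (ii) and Yano's extrapolation theorem \cite{Ya} show that $M_\cB$ is bounded from $L(\log L)^k$ to $L^1$ on each ball. Continuous functions are dense in $L(\log L)^k$ of a ball, so differentiation follows in the usual way.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c2}]
Sufficiently thin tubes turn an $(N,\epsilon)$-tree of directions into an $(N,2\epsilon)$-tree in $\cB_\Omega$. Conversely, consider an $(N,\epsilon)$-tree in $\cB_\Omega$ with $\epsilon\le1/8$. A tube $K$ of length $1$, direction $u$ and cross-sectional diameter $r$ satisfies
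$$w_K(\xi)\le|\xi\cdot u|+r|\xi|\le2w_K(\xi).$$
If $K_\theta$ has $|\omega\cdot u|<r|\omega|$, then \eqref{tree} gives $|\xi_v-i\omega|<4\epsilon|\omega|$ for every prefix $vi$ of $\theta$. This cannot hold for two different strings $\theta$, since at the vertex where they separate it would give $|\omega|<8\epsilon|\omega|$. So one half of the tree contains no such tube, and the directions in that half form an $(N-1,4\epsilon)$-tree. The first two assertions now follow from Theorem \ref{t1}.

For the last one, we claim that a dyadic interval of rank at least $r+s$ contains $s+1$ dyadic intervals of equal length and rank at least $r$. This is clear for $s=0$. For the inductive step, apply the claim for $s$ to two halves of rank at least $r+s$. Keep the family whose intervals are longer, and add to it an interval of the same length that contains a member of the other family.

Take $s=N$, and let $c_0<c_1$ be the centers of the two extreme intervals. Every slope $t$ in the interval with center $c_i$ satisfies $|(t-c_0)/(c_1-c_0)-i|\le1/(2N)$. If $\lambda(\Omega)\ge N^2$, we may iterate this $N$ times. We obtain an $(N,1/(2N))$-tree of directions with $\omega=(1,0)$ and $\xi_v=(-c_0,1)/(c_1-c_0)$. Thus $\Lambda(\cB_\Omega)\ge\lfloor\lambda(\Omega)^{1/2}\rfloor$, and Theorem \ref{t1}(i) applies with $\alpha=1/2$.
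\end{proof}

\section{Proof of Lemma \ref{l1}}\label{s3}

Put $\epsilon=1/N$. We may assume that $\omega=(1,0,\dots,0)$, and we write $z=(x,y)\in\R\times\R^{n-1}$. Translate and dilate the sets of the tree so that $0\in K_\theta$ and $w_{K_\theta}(\omega)=1/4$. For $i=0,1$ consider the arcs
$$A_i=\Big[\frac i2,\frac{i+1}2\Big),\qquad A_i'=\Big(\frac i2+\frac\epsilon4,\frac{i+1}2-\frac\epsilon4\Big)$$
in $\R/\Z$. Let the phases $\phi_v$ be independent and uniformly distributed in $\R/\Z$. Define the random sets
$$T_\theta=\{z:\ \phi_v+(\xi_v-i\omega)\cdot z\in A_i\text{ for every prefix $vi$ of }\theta\},\qquad U=\bigcup_\theta T_\theta.$$
Define $T'_\theta$ and $U'$ in the same way with the arcs $A_i'$. By \eqref{tree},
\begin{equation}\label{inside}
z\in T'_\theta\quad\Longrightarrow\quad z+K_\theta\subset T_\theta.
\end{equation}

Fix $z$ with $|x|\le1/2$. Call the edge from $v$ to $vi$ open if $\phi_v+\xi_v\cdot z\in A_i+ix$. Then $z\in U$ exactly when there is an open path of length $N$ from the root. Each edge is open with probability $1/2$. The two edges leaving a vertex are both open with probability $|A_0\cap(A_1+x)|=|x|$, and different vertices are independent. So the probability $q_j$ of an open path of length $j$ satisfies
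$$q_0=1,\qquad q_{j+1}=q_j-|x|q_j^2.$$
It follows that $1/q_{j+1}\ge1/q_j+|x|$, and hence
\begin{equation}\label{up}
\Pr(z\in U)\le\frac1{N|x|}.
\end{equation}

With the arcs $A_i'$, the corresponding probabilities satisfy $q'_{j+1}\ge(1-\epsilon)q_j'-|x|(q_j')^2$. If $|x|\le1/4$, then $1-\epsilon-|x|q_j'\ge1/4$, so
$$\frac1{q'_{j+1}}\le\frac1{q_j'(1-\epsilon-|x|q_j')}\le\frac1{1-\epsilon}\Big(\frac1{q_j'}+4|x|\Big).$$
Since $(1-\epsilon)^{-N}\le4$, we obtain
\begin{equation}\label{low}
\Pr(z\in U')\ge\frac1{4(1+4N|x|)}\qquad(|x|\le1/4).
\end{equation}

Let $\gamma=(1-\alpha)/(16n)$. Choose balls $B\subset B^*$ in $\R^{n-1}$ such that $|B^*|\le2|B|$ and $B^*$ contains all points within $\max_\theta\operatorname{diam}K_\theta$ of $B$. Put
$$F=U'\cap\{|x|\le1/4,\ y\in B\},\qquad E=U\cap\{\gamma\le|x|\le1/2,\ y\in B^*\}.$$
By \eqref{up} and \eqref{low},
$$\mathbb E|F|\ge\frac{\log(1+N)}{8N}|B|,\qquad\mathbb E|E|\le\frac{4\log(1/(2\gamma))}{N}|B|.$$
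So for some choice of phases we have $|F|>\dfrac{\log N}{32\log(1/(2\gamma))}|E|$.

Let $z\in F$, say $z\in T'_\theta$. By \eqref{inside}, the set $K=z+K_\theta$ lies in $E$ except for its part in the slab $\{|x|<\gamma\}$. Each section of $K$ perpendicular to $\omega$ has measure at most $4n|K|$, because $K$ contains two cones over it whose heights add up to $1/4$. The slab therefore contains at most the fraction $8n\gamma=(1-\alpha)/2$ of $K$. Hence $M_\cB\chi_E>\alpha$ on $F$, and in particular $|E|>0$. \qed

\section{Proof of Lemma \ref{l2}}\label{s4}

The inclusion--exclusion argument below is that of Parcet and Rogers \cite[Section 1]{PR}, and the final absorption goes back to \cite{NSW} and to an argument of Christ used in \cite{PR}. The difference is that only some groups of coordinates need to be localized, and which ones depends on $K$.

After a linear change of variables, $e_1,\dots,e_n$ is the standard basis. By John's theorem we may translate each $K\in\cS$ so that $L_KB\subset K\subset nL_KB$, where $B$ is the open unit ball and $L_K$ is an invertible matrix. Then $2|L_K^T\xi|\le w_K(\xi)\le2n|L_K^T\xi|$. Fix a Schwartz function $\varphi\ge0$ with $\varphi\ge1$ on $2nB$ and with $\widehat\varphi$ supported in $(2n)^{-1}B$. For $r>0$ let
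$$\varphi_{K,r}(z)=|\det(rL_K)|^{-1}\varphi((rL_K)^{-1}z).$$
Then $\widehat\varphi_{K,r}$ is supported in $\{rw_K(\xi)\le1\}$. For $f\ge0$ and any $g$,
\begin{equation}\label{smooth}
M_{\{K\}}f\le C\sup_{r>0}\varphi_{K,r}*f,\qquad|\varphi_{K,r}*g|\le CM_{\{K\}}g.
\end{equation}

Let $Q=\lceil2n/\eta\rceil$. Call $J\subset\{1,\dots,n\}$ \emph{bad} for $K$ if it is the support of some $\nu\in\Z^n$ with $\max_i|\nu_i|=Q$ and $K\in\cS[\zeta_K(\nu),\eta]$. After dividing $\cS$ into at most $2^{2^n}$ parts, we may assume that all its members have the same family $\Gamma$ of bad sets.

We ignore the null set of $\xi$ with a vanishing coordinate. Let $\xi_i^*$ be the largest power of $2$ not exceeding $|\xi_i|$, and let $\chi_{J,K}$ be the characteristic function of
$$\{\xi:\ a_i(K)\xi_i^*\le4Q\,a_j(K)\xi_j^*\text{ for all }i,j\in J\}.$$
We claim that
\begin{equation}\label{cover}
w_K(\xi)\le\frac\eta2\|\xi\|_K\quad\Longrightarrow\quad\prod_{J\in\Gamma}(1-\chi_{J,K}(\xi))=0.
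\end{equation}
To see this, let $\xi'=Q\xi/\|\xi\|_K$ and let $\nu_i$ be an integer nearest to $a_i(K)\xi_i'$. Then $\max|\nu_i|=Q$, and \eqref{triv} gives $w_K(\zeta_K(\nu))\le\eta Q/2+n/2<\eta Q$. So the support $J$ of $\nu$ is bad. For $i\in J$ we have $1/2\le a_i(K)|\xi_i'|\le Q$, and therefore $\chi_{J,K}(\xi)=1$.

Let $f\ge0$ be a Schwartz function. For $\Gamma'\subset\Gamma$, let $P_{\Gamma',K}$ be the Fourier multiplier operator with symbol $\prod_{J\in\Gamma'}\chi_{J,K}$. It depends on $K$ only through the list $\bk$ of the ratios $a_i(K)/a_j(K)$ with $i,j\in J\in\Gamma'$. We write it as $P_{\Gamma',\bk}$, and we let $\cS_{\Gamma',\bk}$ consist of the members of $\cS$ with list $\bk$.

For fixed $\Gamma'$, these symbols are constant on products of dyadic intervals, and at most $Q^C$ of them are nonzero at any point. By the Marcinkiewicz multiplier theorem \cite[Theorem 6.2.4]{Gr}, a symbol $m$ that is constant on products of dyadic intervals has $L^p$ multiplier norm at most $(p')^C\|m\|_\infty$. Khintchine's inequality then shows that
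\begin{equation}\label{LP}
G_{\Gamma'}=\Big(\sum_\bk|P_{\Gamma',\bk}f|^2\Big)^{1/2}\quad\text{satisfies}\quad\|G_{\Gamma'}\|_p\le(p'Q)^C\|f\|_p.
\end{equation}
Suppose that $\Gamma'\neq\emptyset$, and fix $J\in\Gamma'$. For each $\nu$ with support $J$, the line spanned by $\zeta_K(\nu)$ is the same for all $K\in\cS_{\Gamma',\bk}$. Since $J$ is bad, $\cS_{\Gamma',\bk}$ is covered by at most $(2Q+1)^n$ cancellation sets. Thus
\begin{equation}\label{pieces}
\mu(\cS_{\Gamma',\bk})\le H:=(2Q+1)^n\sup_\xi\mu(\cS[\xi,\eta]).
\end{equation}

Let $\Pi_K=\sum_{\Gamma'\subset\Gamma}(-1)^{\#\Gamma'}P_{\Gamma',K}$, whose symbol is the product in \eqref{cover}. Then
\begin{equation}\label{incl}
\varphi_{K,r}*f=\varphi_{K,r}*\Pi_Kf-\sum_{\emptyset\ne\Gamma'\subset\Gamma}(-1)^{\#\Gamma'}\varphi_{K,r}*P_{\Gamma',K}f.
\end{equation}

By \eqref{cover}, the first term on the right has Fourier support in $\{r\|\xi\|_K\le2/\eta\}$. Let $A$ be the diagonal matrix with entries $ra_i(K)$. Take a Schwartz function $\psi$ with $\widehat\psi=1$ on $[-2/\eta,2/\eta]^n$ and $|\psi(z)|\le C\eta^{-n}(1+|z|)^{-n-1}$. The first term is unchanged by convolution with $\psi_A=(\det A)^{-1}\psi(A^{-1}\,\cdot)$. The rows of $A^{-1}rL_K$ have length at most $1$, so $\int\varphi_{K,r}(z)(1+|A^{-1}z|)^{n+1}\,dz\le C$. Consequently
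$$|\psi_A*\varphi_{K,r}(z)|\le C\eta^{-n}(\det A)^{-1}(1+|A^{-1}z|)^{-n-1}.$$
So the first term is at most $C\eta^{-n}\sum_{\Gamma'}M_{\rm str}G_{\Gamma'}$. Here $M_{\rm str}$ is the strong maximal operator, whose norm on $L^p$ is at most $(Cp')^n$.

For the remaining terms, fix $\Gamma'\ne\emptyset$ and $0<t\le1$. Write $G=G_{\Gamma'}$, and let $g_\bk$ be the restriction of $P_{\Gamma',\bk}f$ to the set where its modulus exceeds $tG$. Then $\sum_\bk|g_\bk|^p\le t^{p-2}G^p\le t^{-p}G^p$, and
$$\sup_\bk M_{\cS_{\Gamma',\bk}}(P_{\Gamma',\bk}f)\le tM_\cS G+\Big(\sum_\bk(M_{\cS_{\Gamma',\bk}}g_\bk)^p\Big)^{1/p}.$$
By \eqref{pieces}, the right side has $L^p$ norm at most $(t\mu(\cS)+H/t)\|G\|_p$. Combining this with \eqref{smooth}, \eqref{LP} and \eqref{incl}, we find that
$$\mu(\cS)\le D\,(1+t\mu(\cS)+H/t),\qquad D=(p'/\eta)^C.$$
Since $\mu(\cS)$ is finite, the choice $t=1/(2D)$ proves the lemma. \qed

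\section{Proof of Lemma \ref{l3}}\label{s5}

We choose the vectors one at a time. We prove by induction on $k\le n$ that there are $N^{-C}\le\eta_k\le1/2$ and $0\le b_k\le N^C$ for which the following holds.

\begin{quote}
For every $0<\tau\le1/2$ there are $\cS'\subset\cS$ and independent vectors $e_1,\dots,e_k$ such that $\mu(\cS')\ge\tau^{b_k}\mu(\cS)$ and $\mu(\cS'[\xi,\eta_k])\le\tau\mu(\cS')$ for all $\xi$ in their span.
\end{quote}

For $k=1$ take $\eta_1=1/2$, $b_1=0$ and $\cS'=\cS$. All cancellation sets are then empty.

Assume the statement for some $k<n$, and let $\tau$ be given. Set
\begin{gather*}
\kappa=\frac{\eta_k}{(4n+4)N},\qquad\eta_{k+1}=\frac\kappa{4n},\qquad Q=\lceil1/\kappa\rceil,\qquad R=n^2+N(2Q+1)^k,\\
\beta=n!+n+n^2(2\log_2(1/\kappa)+1),\qquad\sigma=\frac\tau{n\beta}.
\end{gather*}
Apply the statement with $\sigma^{R+1}$ in place of $\tau$. This gives a collection $\cS_1$ and vectors $e_1,\dots,e_k$, whose span we call $W$.

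\medskip
\noindent\emph{Step 1: Pruning.} Given a nonempty $\cT\subset\cS_1$, put two indices $i,j\le k$ in the same \emph{block} if $a_i(K)/a_j(K)$ is constant on $\cT$. Suppose that $\nu\in\Z^k$ has $\max|\nu_i|=Q$ and is supported in one block. Then the ray $\{s\zeta_K(\nu):s>0\}$ is the same for all $K\in\cT$. We call the vectors on these rays \emph{admissible}.

Starting from $\cT=\cS_1$, we make the following moves for as long as one is possible.
\begin{enumerate}[(a)]
\item If $i$ and $j$ lie in different blocks, and some level set of $a_i/a_j$ in $\cT$ has $\mu>\sigma\mu(\cT)$, replace $\cT$ by that level set.
\item Suppose that $\omega$ is admissible, $\xi\in\R^n$, and both of the collections
$$\{K\in\cT:\ w_K(\xi-i\omega)\le w_K(\omega)/N\},\qquad i=0,1,$$
have $\mu>\sigma\mu(\cT)$. Let $d_\omega(\cdot)$ be the largest $d$ for which a collection contains a $(d,1/N)$-tree with axis $\omega$. Replace $\cT$ by whichever of the two collections has the smaller $d_\omega$, choosing either in case of a tie.
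\end{enumerate}
In (b), trees of equal depth in the two collections can be joined at a root labeled $\xi$. So the move strictly decreases $d_\omega(\cT)$, which lies between $0$ and $N-1$. (This is the halving argument of Littlestone \cite{Li}.) As $\cT$ shrinks, blocks can only merge, the ray of a given $\nu$ does not change, and $d_\omega(\cT)$ does not increase. Hence (b) is used fewer than $N$ times for each $\nu$, and (a) is used at most once for each pair $i,j$.

The process therefore stops after at most $R$ moves, at a collection $\cS'$ with $\mu(\cS')\ge\sigma^R\mu(\cS_1)$. Since $\sigma\ge\tau^{1+\log_2(n\beta)}$, we have $\mu(\cS')\ge\tau^{b_{k+1}}\mu(\cS)$ with
$$b_{k+1}=(1+\log_2(n\beta))\,((R+1)b_k+R)\le N^C.$$

From now on, blocks and admissible vectors refer to $\cS'$. Call a subcollection of $\cS'$ \emph{negligible} if it has $\mu\le\sigma\mu(\cS')$, and \emph{large} if it has $\mu>\beta\sigma\mu(\cS')$. The collection $\cS'$ itself is large. We have arranged the following.
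\begin{enumerate}[(P1)]
\item $\cS'[\xi,\eta_k]$ is negligible for every $\xi\in W$.
\item If $i,j$ lie in different blocks, every level set of $a_i/a_j$ in $\cS'$ is negligible.
\item If $\omega$ is admissible and $\xi\in\R^n$, at least one of the two collections $\{K\in\cS':w_K(\xi-i\omega)\le w_K(\omega)/N\}$, $i=0,1$, is negligible.
\end{enumerate}

\medskip
\noindent\emph{Step 2: The choice of $e_{k+1}$.} For $h\in W$ and a block $l$, let $h_l$ be the part of $h$ in the span of the $e_i$ with $i\in l$. Then $\|h\|_K=\max_l\|h_l\|_K$. Fix an index $i\in l$ and write $A_l(K)=a_i(K)$. The quotient $\|h_l\|_K/A_l(K)$ is independent of $K\in\cS'$.

Fix $e\notin W$. For each block $l$ let
$$\rho_l=\inf\big\{\rho:\ \{K\in\cS':w_K(u)\le\rho A_l(K)\}\text{ is large for some }u\in e+W\big\}.$$
We have $\rho_l<\infty$ because $\cS'$ is large. We have $\rho_l>0$ because each of the finitely many norms $w_K$ is bounded below on $e+W$. Choose $u^l\in e+W$ such that $\{K\in\cS':w_K(u^l)\le2\rho_lA_l(K)\}$ is large, and define
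$$e_{k+1}=e+\sum_l(u^l-e)_l.$$
Thus $e_{k+1}\in e+W$, and $(e_{k+1}-u^l)_l=0$ for each block $l$.

\medskip
\noindent\emph{Step 3: The main estimate.} We claim that for every $d\in W$,
\begin{equation}\label{claim}
\mu\big(\{K\in\cS':\ w_K(e_{k+1}+d)<\kappa\|d\|_K\}\big)\le\tau\mu(\cS').
\end{equation}
Suppose not, and put $u'=e_{k+1}+d$. Since $\tau=n\beta\sigma$, there is a block $l$ for which $\{K:w_K(u')<\kappa\|d_l\|_K\}$ is large. In particular $d_l\ne0$. The definition of $\rho_l$ gives $\rho_lA_l(K)\le\kappa\|d_l\|_K$ on $\cS'$. Put $u=u^l$ and $h=u'-u\in W$, so that $h_l=d_l$. We then have large collections $\cT$ and $\cT'$ with
\begin{equation}\label{two}
w_K(u)\le2\kappa\|h_l\|_K\ \text{ on }\cT,\qquad w_K(u')\le\kappa\|h_l\|_K\ \text{ on }\cT'.
\end{equation}
We will use them to contradict (P3). Only blocks $j$ with $h_j\neq0$ are considered below.

Remove from $\cT$ and $\cT'$ the members of $\cS'[h_j,\eta_k]$ for every $j$. Remove also every $K$ with $\kappa<\|h_i\|_K/\|h_j\|_K<1/\kappa$ for some blocks $i\ne j$. By (P1) and (P2), we have removed at most $\beta-n!$ negligible collections. Divide what remains of $\cT$ according to the order of the numbers $\|h_j\|_K$, and do the same for $\cT'$. There are at most $n!$ orders. So we may replace $\cT$ and $\cT'$ by non-negligible subcollections, on each of which
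\begin{itemize}
\item the order of the numbers $\|h_j\|_K$ does not depend on $K$;
\item of any two of these numbers, the smaller is at most $\kappa$ times the larger;
\item $w_K(h_j)\ge\eta_k\|h_j\|_K$ for every $j$.
\end{itemize}

Let $I$ be the set of blocks $i$ with $\|h_i\|_K\ge\|h_l\|_K$ on $\cT'$. It contains $l$. Let $j$ be the member of $I$ for which $\|h_j\|_K$ is largest on $\cT$. Then $\|h_l\|_K\le\|h_j\|_K$ on both $\cT$ and $\cT'$. Put
$$\xi=u'-\sum_{i\notin I}h_i=u+\sum_{i\in I}h_i.$$
Using the first expression on $\cT'$ and the second on $\cT$, we obtain from \eqref{triv} and \eqref{two} that
$$w_K(\xi)\le(n+1)\kappa\|h_j\|_K\ \text{ on }\cT',\qquad w_K(\xi-h_j)\le(n+2)\kappa\|h_j\|_K\ \text{ on }\cT.$$

It remains to replace $h_j$ by an admissible vector. Write $h_j=\sum t_ie_i$, and let $\nu_i$ be an integer nearest to $Qa_i(K)t_i/\|h_j\|_K$. These numbers do not depend on $K\in\cS'$. Neither does the admissible vector $\omega=\|h_j\|_K\,\zeta_K(\nu)/Q$. It satisfies $w_K(h_j-\omega)\le n\kappa\|h_j\|_K$, and so $w_K(\omega)\ge\eta_k\|h_j\|_K/2$ on $\cT\cup\cT'$. Since $(2n+2)\kappa=\eta_k/(2N)$, we conclude that
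$$w_K(\xi)\le w_K(\omega)/N\ \text{ on }\cT',\qquad w_K(\xi-\omega)\le w_K(\omega)/N\ \text{ on }\cT.$$
This contradicts (P3) and proves \eqref{claim}.

\medskip
\noindent\emph{Step 4: Closing the induction.} Let $\xi$ lie in the span of $e_1,\dots,e_{k+1}$. If $\xi\in W$, then (P1) gives $\mu(\cS'[\xi,\eta_{k+1}])\le\tau\mu(\cS')$. Otherwise we may scale so that $\xi=e_{k+1}+d$ with $d\in W$. By \eqref{triv},
$$\|\xi\|_K\le\max\{2w_K(e_{k+1}),\|d\|_K\}\le2w_K(\xi)+2n\|d\|_K.$$
Since $\eta_{k+1}\le1/4$, every $K\in\cS'[\xi,\eta_{k+1}]$ satisfies $w_K(\xi)<4n\eta_{k+1}\|d\|_K=\kappa\|d\|_K$. The required bound now follows from \eqref{claim}. The case $k=n$ is the lemma. \qed

\section{Two examples}\label{s6}

If the vectors $\xi_v$ and $\omega$ of a tree of directions lie in one plane, the tree is visible in the shadow on that plane. Our first example shows that in general no shadow need see it.

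\begin{thm}\label{t2}
There is a set $\Omega\subset\mathbb S^2$ such that $M_\Omega$ is unbounded on $L^p(\R^3)$ for every $1\le p<\infty$, while
$$\sup_P\|D_{P\Omega}\|_{L^2(\R^2)\to L^2(\R^2)}<\infty.$$
Here $P$ ranges over the linear maps of $\R^3$ onto $\R^2$, and $P\Omega$ is the set of directions of the nonzero vectors $Pu$, $u\in\Omega$.
\end{thm}

By Corollary \ref{c2}, the shadows of this set have uniformly bounded lacunary values. So the necessary condition on shadows in \cite[Theorem C]{PR} is not sufficient.

\begin{proof}
For a binary string $v$, let $|v|$ be its length, and let $\beta_v=4^{-j}$, where $j$ is the integer with binary expansion $1v$. These are distinct powers of $4$. Put
$$\gamma_m=4^{-2^{2m+3}},\qquad\epsilon_0=1,\qquad\delta_m=\gamma_m^2\epsilon_m,\qquad\epsilon_{m+1}=\gamma_m^2\delta_m.$$
Define linear forms in $u=(u_0,u_1,u_2)$ by
$$L_\emptyset(u)=u_2,\qquad L_{v0}=L_v,\qquad L_{v1}(u)=L_v(u)-\delta_{|v|}(u_0+\beta_vu_1).$$
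Let $\Theta_N$ consist of the strings of length $2N$ whose first $1$ is in the $N$th place, and let $\Theta=\bigcup_{N\ge1}\Theta_N$. No member of $\Theta$ is a prefix of another. For $\theta\in\Theta$ put $u_\theta=(1,x_\theta,y_\theta)$, where $x_\theta=\beta_\theta$ and $y_\theta$ is determined by $L_\theta(u_\theta)=0$. Let $\Omega$ be the set of directions of these vectors.

Note that $x_\theta\ge\gamma_m$ if one of the first $m+1$ digits of $\theta$ is $1$. If $v$ is a prefix of $\theta$, and $\theta|m$ denotes the prefix of length $m$, then
\begin{equation}\label{Lv}
L_v(u_\theta)=\sum_{m\ge|v|}\theta_{m+1}\,\delta_m(1+\beta_{\theta|m}x_\theta).
\end{equation}
For $\theta\in\Theta_N$ and a proper prefix $v$ of length $m\ge N$, this gives
$$|L_v(u_\theta)/\delta_m-\theta_{m+1}|\le x_\theta+4\delta_{m+1}/\delta_m<1/N.$$
So $\Theta_N$ yields an $(N,1/N)$-tree of directions with axis $(1,0,0)$, and $M_\Omega$ is unbounded by Corollary \ref{c2}.

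Now fix $P$, and let $z$ be a unit vector in its kernel. For $X\subset\Theta$, let $\mu_P(X)$ be the $L^2$ norm of the planar operator for the directions $Pu_\theta$, $\theta\in X$. Two independent linear forms $F,G$ vanishing at $z$ give coordinates in the plane, and $\mu_P$ does not depend on the choice of coordinates. The case $n=2$ of \cite[Theorem A]{PR} states that
\begin{equation}\label{ao}
\mu_P(X)\le C\Big(1+\sup_{k\in\Z}\mu_P\big(\{\theta\in X:2^k<|G(u_\theta)/F(u_\theta)|\le2^{k+1}\}\big)\Big).
\end{equation}
Call a string $v$ \emph{active} if $|L_v(z)|\le\epsilon_{|v|}$. The empty string is active, and so is every prefix of an active string. Let $X_v$ be the set of $\theta\in\Theta$ with prefix $v$.

\emph{If $v$ is inactive, then $\mu_P(X_v)\le C$.} Let $\theta\in X_v$. Either $L_v(u_\theta)=0$, or \eqref{Lv} has a first nonzero term, with index $m$. In the latter case $|L_v(u_\theta)|\le4\gamma_m^2\epsilon_m\le x_\theta\epsilon_{|v|}/100$. Take
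$$F(u)=u_0-z_0L_v(u)/L_v(z),\qquad G(u)=u_1-z_1L_v(u)/L_v(z).$$
Then $0.9x_\theta\le G(u_\theta)/F(u_\theta)\le1.1x_\theta$. So each set on the right of \eqref{ao} has at most one element, and the claim follows.

If only the empty string is active, this finishes the proof. Otherwise $|z_2|\le\epsilon_1+2\delta_0$, and so $z_0^2+z_1^2\ge1/2$.

\emph{At most one string has two active children.} Suppose that $v\ne v'$ both do, with $m=|v|\le|v'|$. Then $|z_0+\beta_vz_1|$ and $|z_0+\beta_{v'}z_1|$ are at most $2\gamma_m^2$, while $|\beta_v-\beta_{v'}|\ge\gamma_m/2$. This forces $|z_0|,|z_1|\le10\gamma_m$, which is impossible.

Thus the active strings form at most two maximal paths from the root. Apart from at most two active members, $\Theta$ is covered by the sets $X_v$ with $v$ an inactive child of a string on one of these paths. Fix such a path $v_0,v_1,\dots$, finite or infinite, and let $v_m'$ be the sibling of $v_{m+1}$. We may set aside the children of the last string of the path, if there is one, and the at most one $v_m'$ that consists of zeros. It remains to bound $\mu_P$ of the union of the other sets $X_{v_m'}$ with $v_m'$ inactive. On such a set, $x_\theta\ge\gamma_m$.

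Let $L_*$ be the last of the forms $L_{v_m}$, or their limit. Then $|L_*(z)|\le\epsilon_{m+1}$ whenever $v_{m+1}$ is defined. Take
$$F(u)=z_1u_0-z_0u_1,\qquad G(u)=L_*(u)-L_*(z)\frac{z_0u_0+z_1u_1}{z_0^2+z_1^2}.$$
For $\theta\in X_{v'_m}$, the number $L_*(u_\theta)=(L_*-L_\theta)(u_\theta)$ is within $8\delta_{m+1}$ of $\pm\delta_m(1+\beta_{v_m}x_\theta)$. Hence $\delta_m/2\le|G(u_\theta)|\le2\delta_m$. Since the $x_\theta$ are distinct powers of $4$, we also have $x_\theta/10\le|F(u_\theta)|\le2$ for all but at most one $\theta\in\Theta$. After discarding that one,
$$\delta_m/4\le|G(u_\theta)/F(u_\theta)|\le20\delta_m/\gamma_m\qquad(\theta\in X_{v_m'}).$$
No interval $(2^k,2^{k+1}]$ meets two of these ranges. A second application of \eqref{ao} completes the proof.
\end{proof}

The second example shows that the dichotomy of Theorem \ref{t1} requires invariance under dilations. The lattice configuration in it is the usual extremal example for the Szemer\'edi--Trotter theorem.

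\begin{thm}\label{t3}
There is a translation invariant collection $\cB$ of open rectangles in $\R^2$, containing rectangles of arbitrarily small diameter, such that $M_\cB$ is bounded on $L^2(\R^2)$ and unbounded on $L^p(\R^2)$ for every $1\le p<3/2$.
\end{thm}

\begin{proof}
For each integer $Q\ge2$, list as $v_1,v_2,\dots$ the vectors $(q,a)$ with coprime integer entries such that $Q/2\le q\le Q$ and $1\le a\le q$. Their number is comparable to $Q^2$, and the angle between any two has sine at least $1/(2Q^2)$. Let $R_{Q,j}$ be a rectangle with direction $v_j$, length $s_Q(10Q)^{3j}$ and width $s_QQ^{-3}$. Choose $s_Q$ to decrease so fast that every length at stage $Q+1$ is less than a tenth of the width at stage $Q$. Let $\cB$ consist of all translates of these rectangles.

Take a Schwartz function $\varphi\ge0$ on $\R$ with $\varphi\ge1$ on $[-1,1]$ and with $\widehat\varphi$ supported in $[-1,1]$. For a rectangle $R=R_{Q,j}$ with length $\ell$, width $b$ and unit direction $e$, put
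$$m_R(\xi)=\widehat\varphi(\ell\,\xi\cdot e)\,\widehat\varphi(b\,\xi\cdot e^\perp),\qquad n_R(\xi)=\widehat\varphi(\ell\xi_1)\,\widehat\varphi(\ell\xi_2).$$
On nonnegative functions, $M_\cB$ is dominated by the maximal operator of the multipliers $m_R$. The maximal operator of the $n_R$ is dominated by $M_{HL}$. By Plancherel's theorem, the $L^2$ bound follows if $\sum_R|m_R(\xi)-n_R(\xi)|^2\le C$.

The terms with $\ell|\xi|\le2$ are $O(\ell^2|\xi|^2)$. Their sum is bounded because the lengths are lacunary. If $\ell|\xi|>2$, then $n_R(\xi)=0$, and $m_R(\xi)\ne0$ requires $|\xi|\le2/b$. This leaves only one value of $Q$. At that stage at most one rectangle has $2<\ell|\xi|\le10Q^2$. By the separation of the directions, at most one has $\ell|\xi|>10Q^2$ and $\ell|\xi\cdot e|\le1$. This proves the $L^2$ bound.

For the lower bound, fix a large $Q$ and rescale so that $s_Q=1$. Let $r=Q^{-3}$, and let $E$ be the $r$-neighborhood of $\Z^2$. It has density $\pi Q^{-6}$. For $v_j=(q,a)$, the $r/2$-neighborhood of $\Z^2+\R v_j$ is
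$$H_j=\{z:\operatorname{dist}(qz_2-az_1,\Z)<r|v_j|/2\}.$$
As subsets of $\R^2/\Z^2$, the $H_j$ have measure comparable to $Q^{-2}$. They are pairwise independent, because no two of the $v_j$ are parallel. By the Cauchy--Schwarz inequality, their union has measure at least $c$.

Each point of $H_j$ lies in a translate of $R_{Q,j}$ whose axis is contained in $\Z^2+\R v_j$. The lattice points on this axis are $|v_j|\le2Q$ apart, so $M_\cB\chi_E\ge cr/Q=cQ^{-4}$ on $H_j$. Restricting $E$ to a large square gives $\|M_\cB\|_{L^p\to L^p}^p\ge c^{\,p+1}Q^{6-4p}$. This is unbounded in $Q$ when $p<3/2$.
\end{proof}

\section{Concluding remarks}\label{s7}

Theorem \ref{t1} determines when $M_\cB$ is bounded, but it does not determine the norm. For $1<p\le2$ it gives
$$c\,(\log\Lambda(\cB))^{1/p}\le\|M_\cB\|_{L^p\to L^p}\le(p')^{\Lambda(\cB)^C}.$$
Some exponential growth in the upper bound is unavoidable when $p<2$. For $2^N$ equally spaced directions in the plane, the proof of Corollary \ref{c2} gives $\Lambda\le N+C$, while the characteristic function of a disc shows that the norm is at least $c\,2^{N(2/p-1)}$. We do not know whether $\Lambda(\cB)^C$ can be replaced by $C\Lambda(\cB)$, nor the best exponent $k$ in Corollary \ref{c1}.

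Parcet and Rogers also asked whether every set of directions with a bounded maximal operator is a finite union of sets that are lacunary of finite order in their sense, which uses orthonormal bases. The bases produced by Lemma \ref{l3} need not be orthonormal, and we have not settled that question.

Finally, the logarithm in Theorem \ref{t1}(i) is the same one that appears in \cite{BK}. Is it optimal? That is, are there convex bases with $\Lambda(\cB)$ finite but arbitrarily large such that $|\{M_\cB\chi_E>1/2\}|\le C\log\Lambda(\cB)\,|E|$ for all measurable sets $E$?

\end{document}
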